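# A nearly optimal bound for the Davenport constant, and a proof of the additive basis conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite abelian group $G$ of rank $r$ satisfies
$$\mathsf D^*(G)\le \mathsf D(G)\le C_0\,48^{\log^* r}\,\mathsf D^*(G),$$
where $C_0$ is absolute and $\log^*$ is the iterated logarithm. The previous general upper bounds can be quadratic in $\mathsf D^*(G)$. The result follows from a criterion for the subsums of a sequence to cover $G$. For $G=\mathbb F_p^r$ we prove this criterion with the constant $2$. Hence the union of any $2(p-1)$ bases of $\mathbb F_p^r$ is an additive basis, which proves the conjecture of Jaeger, Linial, Payan and Tarsi for every prime.

## 1. Introduction

Let $G$ be a finite abelian group with invariant factors $n_1,\dots,n_r$. The Davenport constant $\mathsf D(G)$ is the least length that forces a sequence over $G$ to have a nonempty zero-sum subsequence. Put $\mathsf d^*(G)=\sum(n_i-1)$ and $\mathsf D^*(G)=\mathsf d^*(G)+1$. Then $\mathsf D(G)\ge \mathsf D^*(G)$, with equality for $p$-groups and in rank at most two (Kruyswijk; Olson [12]).

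The main conjectures asserting that $\mathsf D$ stays close to $\mathsf D^*$ were recently disproved. Gao, Geroldinger, Wang and Zeng [5] showed that $\mathsf D(C_n^r)>\mathsf D^*(C_n^r)$ when $n$ is not a prime power and $r$ is large. Wang [16] showed that $\mathsf D-\mathsf D^*$ is unbounded in every rank $r\ge5$. This leaves the basic question of how much larger than $\mathsf D^*(G)$ the Davenport constant can be.

To our knowledge, the best general upper bounds are
$$\mathsf D(G)\le \exp(G)\Big(1+\ln\frac{|G|}{\exp(G)}\Big),\qquad \mathsf D(G)\le \frac{16}{5}\,r\exp(G).$$
The first is due to van Emde Boas and Kruyswijk [4] and the second to Wang [16]. Han and Zhang [6] obtained $\mathsf D(C_n^r)<4.86\,rn$ (as reported in [11]). Both general bounds can be far from $\mathsf D^*$: for $G=C_2^m\oplus C_{2m}$ they have order $m^2$, while $\mathsf D^*(G)=3m$.

Let $\log^* r$ be the number of times $\log_2$ must be applied to $r$ to reach a value at most $1$. For a sufficiently large absolute constant $C_0$, put
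$$\kappa(r)=\min\big\{\,2\log_2(8r),\ C_0\,48^{\log^* r}\,\big\}.$$
This function grows more slowly than every fixed iterate of the logarithm.

**Theorem 1.** *Every finite abelian group $G$ of rank $r\ge1$ satisfies $\mathsf D(G)\le(\kappa(r)+1)\,\mathsf D^*(G)$.*

The factor cannot be replaced by $1+o(1)$, since Wang's examples of rank five have $\mathsf D/\mathsf D^*\ge 17/16$. We do not prove that it can be replaced by a constant. For homocyclic groups, Wang's bound remains the better one.

For a sequence $S$, let $\Sigma(S)$ be the set of its subsums, including the empty sum. We say that $S$ *covers* $G$ if $\Sigma(S)=G$. For a subgroup $K$, write $S\cap K$ and $S\setminus K$ for the terms inside and outside $K$, counted with multiplicity.

**Theorem 2.** *Let $G$ have rank at most $r$. If $|S\setminus K|\ge\kappa(r)\,\mathsf d^*(G/K)$ for every subgroup $K\le G$, then $S$ covers $G$.*

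In particular, the multiset union of any $\kappa(r)(\exp(G)-1)$ or more generating sets covers $G$. The previous bounds were $O(p\log r)$ bases for $\mathbb F_p^r$, by Alon, Linial and Meshulam [1], and about $2\exp(G)\ln\log_2|G|$ generating sets in general, by Lev, Muzychuk and Pinchasi [9] (see also [7]).

The additive basis conjecture of Jaeger, Linial, Payan and Tarsi [8] asserts that for $\mathbb F_p^r$ a number of bases depending only on $p$ suffices. It is trivial for $p=2$, and Yu [17] proved it for $p=3$. We prove it for all primes.

**Theorem 3.** *Let $p$ be prime and let $S$ be a sequence over $\mathbb F_p^r$. If $|S\setminus K|\ge 2(p-1)\operatorname{codim}K$ for every subspace $K$, then $S$ covers $\mathbb F_p^r$. In particular, the multiset union of any $2(p-1)$ bases covers $\mathbb F_p^r$.*

This is optimal up to a factor $2$, since $p-2$ copies of one basis do not cover.

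Sections 2–5 prove Theorems 1 and 2. Section 6 proves Theorem 3 and is independent of them.

## 2. The logarithmic bound

We use the strategy of [1, 9] of growing two sumsets until they must meet. The growth comes from an isoperimetric inequality along a chain of subgroups.

**Lemma 4.** *Let $Q'=Q/\langle g\rangle$, where $g$ has order $m>1$. List the invariant factors of $Q$ and $Q'$ in decreasing order as $n_a$ and $n'_a$, padded with ones. Then $n'_a\mid n_a$ for all $a$. If $b$ is the last index with $n'_b\ne n_b$, then*
$$\mathsf d^*(Q)-\mathsf d^*(Q')\ge (m-1)\,n'_b .$$

*Proof.* The number of $a$ with $p^{e+1}\mid n_a$ is the $p$-rank of $p^eQ$. The group $p^eQ'$ is a quotient of $p^eQ$ by a cyclic group, so its $p$-rank is smaller by $0$ or $1$. Hence $n_{a+1}\mid n'_a\mid n_a$.

Put $\mu_a=n_a/n'_a$. Then $\prod\mu_a=m$, and $n'_a\ge n'_b\,\mu_{a+1}\cdots\mu_b$ for $a\le b$. Telescoping gives $\sum_{a\le b}n'_a(\mu_a-1)\ge n'_b(m-1)$. ∎

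Applying the lemma successively to a basis of a subgroup $K\le H$ gives
$$\mathsf d^*(H)\ge \mathsf d^*(K)+\mathsf d^*(H/K).\tag{1}$$

**Theorem 2 implies Theorem 1.** Write $\kappa=\kappa(r)$. Let $|S|>(\kappa+1)\mathsf d^*(G)$, and assume that no term is zero. Choose $H\le G$ maximizing $|S\cap H|-(\kappa+1)\mathsf d^*(H)$. The maximum is positive, so $S\cap H$ contains a term $g$.

By maximality and (1), every proper subgroup $K<H$ misses at least $(\kappa+1)\mathsf d^*(H/K)\ge\kappa\,\mathsf d^*(H/K)+1$ terms of $S\cap H$. So the terms other than $g$ cover $H$. They represent $-g$, which gives a nonempty zero sum. ∎

For a nonempty $A\subseteq G$ and $g\in G$, put $A_j=A+\{0,g,\dots,jg\}$. Since $A_{j+1}\setminus A_j\subseteq g+(A_j\setminus A_{j-1})$,
$$j\mapsto |A_j|\ \text{ is concave.}\tag{2}$$

**Proposition 5.** *Theorem 2 holds with $C=2\log_2(8r)$ in place of $\kappa(r)$.*

*Proof.* For nonempty $A\subseteq G$ put $\Delta(A)=\ln(|G|/|A|)$ and $\delta_A(g)=|(A+g)\setminus A|/|A|$. We first prove
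$$\sum_{g\in S}\delta_A(g)\ \ge\ C\max\{\Delta(A),\ \Delta(A)^2/(2r)\}.\tag{3}$$

Scan the terms in order of increasing $\delta_A$, keeping those not generated by earlier ones. Since $S$ generates $G$, this gives a chain $0=H_0<\dots<H_s=G$ with $H_j=H_{j-1}+\langle g_j\rangle$. Put
$$m_j=[H_j:H_{j-1}],\quad \delta_j=\delta_A(g_j),\quad e_j=\mathsf d^*(G/H_{j-1})-\mathsf d^*(G/H_j),\quad Y=\sum_j e_j\delta_j .$$
Apply the hypothesis to the subgroup generated by the terms with $\delta_A\le t$. It shows that at least $C\sum_{\delta_j>t}e_j$ terms have $\delta_A>t$. Integrating over $t\ge0$, the left side of (3) is at least $CY$.

Put $b_j=(m_j-1)/e_j$. Lemma 4 bounds $b_j$ by $1/n'_b$ for some index $b\le r$. The values $n'_b$ that occur with a given index form a strict divisor chain. Hence $b_j\le1$ and $\sum b_j\le 2r$.

Let $X$ be uniform on $A$. The chain rule for entropy gives $\ln|A|=\sum_j\mathbb H(X+H_{j-1}\mid X+H_j)$. For fixed $j$, partition $A$ into full cosets of $\langle g_j\rangle$ and $\delta_j|A|$ maximal progressions of difference $g_j$. Each piece lies in one coset of $H_j$.

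On a progression of length $t$, each coset of $H_{j-1}$ has probability at most $\lceil t/m_j\rceil/t\le(1+(m_j-1)/t)/m_j$. On a full coset the bound is $1/m_j$. Conditioning on the piece and using Jensen's inequality, the $j$th entropy is at least $\ln m_j-\ln(1+(m_j-1)\delta_j)$. Therefore
$$\Delta(A)\le\sum_j\ln(1+b_je_j\delta_j)\le\min\{Y,\sqrt{2rY}\},$$
by $\ln(1+x)\le\min\{x,\sqrt x\}$ and Cauchy–Schwarz. This proves (3).

Now let $S_\theta$ retain each term independently with probability $\theta$. Put $A=\Sigma(S_\theta)$ and $f(\theta)=\mathbb E\,\Delta(A)$. Let $A^g$ be the set of subsums of the retained terms other than the term $g$. By (2), $\delta_{A^g}(g)\ge\delta_A(g)$. Differentiating term by term and using (3) and Jensen's inequality,
$$-f'=\sum_{g\in S}\mathbb E\ln\big(1+\delta_{A^g}(g)\big)\ge \ln2\sum_{g\in S}\mathbb E\,\delta_A(g)\ge\gamma\max\{f,\ f^2/(2r)\},$$
where $\gamma=2\ln(8r)$.

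The quadratic bound gives $f(1/\gamma)\le2r$. The linear bound then gives $f(1/2)\le 2re^{1-\gamma/2}=e/4<\ln2$. So some partition of $S$ into $S_1,S_2$ has $|\Sigma(S_1)||\Sigma(S_2)|>|G|^2/4$. Then $|\Sigma(S_1)|+|\Sigma(S_2)|>|G|$, and the two sets sum to $G$. ∎

## 3. Tools

We will remove terms from $S$ in exchange for passing to random quotients of $G$. Subgroups that are much smaller than $G$ are covered by induction.

### Probing

Let $\beta_G(S)=1-|\Sigma(S)|/|G|$. For $K\le G$,
$$\beta_G(S)\le\beta_K(S\cap K)+\beta_{G/K}(S).\tag{4}$$
Also, adjoining terms whose subsums contain $K$ reduces $\beta_G(S)$ to at most $\beta_{G/K}(S)$.

To *boost a term by $m$* is to replace it by $m$ copies with probability $1/m$, and otherwise to delete it. By (2), boosting does not decrease the expectation of $\beta_G$.

A *probing procedure* starts with $K_1=0$. At each step it chooses a remaining term $g$ and an integer $m\ge1$ with $mg\in K_1$. It removes $g$, and with probability $1/m$ (a *success*) it replaces $K_1$ by $K_1+\langle g\rangle$. The choices may depend on earlier outcomes. Each step is a boost in $G/K_1$. So if $P$ denotes the removed terms,
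$$\beta_G(S)\le\mathbb E\,\beta_{G/K_1}(S-P).\tag{5}$$

Suppose always $m\le n$, and let $Z_t$ be the sum of $m$ over the successes among the first $t$ probes. Since $(1-e^{-m/n})/m\ge1/(2n)$, the process $\exp(t/(2n)-Z_t/n)$ is a supermartingale. Hence, for a positive integer $R$,
$$\Pr[\,3Rn\text{ probes are made and }Z_{3Rn}<Rn\,]\le e^{-R/2}.\tag{6}$$

### Splitting

A *rank function* is a nondecreasing integer-valued function $f$ on the subgroups of $G$ with $f(0)=0$ and $f(A+B)+f(A\cap B)\le f(A)+f(B)$. Sums of rank functions are rank functions, as are truncations $\min(f,t)$ for integers $t\ge0$.

**Lemma 6.** *Let $f_1,\dots,f_s$ be rank functions with $|S\setminus K|\ge\sum_i(f_i(G)-f_i(K))$ for all $K$. Then $S$ has disjoint subsequences $S_i$ with $|S_i|=f_i(G)$ and $|S_i\setminus K|\ge f_i(G)-f_i(K)$ for all $K$.*

*Proof.* Each map $X\mapsto f_i(\langle X\rangle)$ defines an integral polymatroid on the terms of $S$. We use two theorems of Edmonds ([3]; see [13, Chapters 44 and 46]).

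- The largest size of a $0/1$ vector in an integral polymatroid $f$ is $\min_X(f(X)+|S-X|)$.
- An integer vector in the polymatroid of $\sum f_i$ is a sum of integer vectors in the polymatroids of the $f_i$.

They give disjoint $S_i$ with $|S_i\cap K|\le f_i(K)$ for all $K$ and $\sum|S_i|\ge\sum f_i(G)$. The lemma follows. ∎

### Sprinkling

The next lemma is proved by Talagrand's induction method [14].

**Lemma 7.** *Let $\mathcal A$ be a nonempty upward closed family of subsets of a finite set, and let $0<\theta\le1/2$. Let $\rho(T)$ be the least number of elements that must be added to $T$ to enter $\mathcal A$. Then $\mathbb E_{2\theta}\,2^{\rho(T)}\le1/\Pr_\theta(\mathcal A)$, where the subscript is the sampling rate.*

*Proof.* Induct on the size of the ground set, the empty case being trivial. Let $a_0\le a_1$ be the $\theta$-probabilities of the two sections of $\mathcal A$ at the last element. Put $x=\min\{a_1/a_0,2\}$, with $1/0=\infty$. By induction,
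$$\mathbb E_{2\theta}2^{\rho}\le \frac{2\theta}{a_1}+(1-2\theta)\min\Big\{\frac1{a_0},\frac2{a_1}\Big\}=\frac{x-2\theta(x-1)}{a_1}\le\frac{x\,(1-\theta(x-1))}{a_1}.$$
Also $\Pr_\theta(\mathcal A)\le a_1(1+\theta(x-1))/x$. The product of the two bounds is at most $1$. ∎

### Scales

Let $\operatorname{len}K$ be the number of prime factors of $|K|$, counted with multiplicity. A *scale system* for $G$ is a strict divisor chain $1=\ell_0\mid\ell_1\mid\dots\mid\ell_J$ with $\ell_JG=0$. For $K\le G$ and $1\le k\le J$, put
$$\lambda_k(K)=\operatorname{len}(\ell_{k-1}K),\qquad d_k(K)=\lambda_k(G)-\lambda_k(K).$$
Write $\lambda(K)$ and $d(K)$ for these vectors. Put $\|x\|=\sum_k\ell_kx_k$ and $\Phi(K)=\|\lambda(K)\|$. Each $\lambda_k$ is a rank function, because $m(A+B)=mA+mB$ and $m(A\cap B)\subseteq mA\cap mB$.

For $K\supseteq K_1$, the number $d_k$ of the subgroup $K/K_1\le G/K_1$ is
$$\bar d_k=\operatorname{len}\frac{\ell_{k-1}G+K_1}{\ell_{k-1}K+K_1}\ \le\ d_k(K).\tag{7}$$
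For $1<m\mid\ell_J$ we have $\Phi(C_m)\ge m$, by considering the least $k$ with $m\mid\ell_k$. Since $\Phi$ is additive on direct sums, (7) with $K_1=K$ gives
$$\Phi(G)-\Phi(K)\ge\Phi(G/K)\ge\mathsf d^*(G/K).\tag{8}$$

For a nondecreasing function $F$ on $\mathbb Z_{\ge0}^J$, call $S$ *$F$-rich in $G$* if $|S\setminus K|\ge F(d(K))$ for all $K\le G$. When $F=c\|\cdot\|$ we say *$c$-rich*. By (7), richness passes to quotients.

Finally, let $\varphi(y)=\alpha y+\alpha'(y-R)_+$ with nonnegative integers $\alpha,\alpha',R$. Then $\varphi(d_k(K))=f(G)-f(K)$ for the rank function
$$f=\alpha\lambda_k+\alpha'\min\{\lambda_k,(\lambda_k(G)-R)_+\}.$$
So Lemma 6 applies to sums of such expressions.

## 4. The recursion

Let $C(L)$ be the least positive integer $c$ such that every $c$-rich sequence covers $G$ whenever $J\le L$ and $\operatorname{len}G\le2^L$. It is finite by Proposition 5 and (8).

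For an integer $L\ge2$ set
$$R=4L,\quad i_0=\lceil\log_2(2R^3)\rceil,\quad N=R^{\,i_0+3},\quad L'=\lceil\log_2(2RN)\rceil .$$
Thus $L'=O((\log L)^2)$.

**Proposition 8.** *We have $C(L)\le48\,C(L')$. Consequently $C(L)=O(48^{\log^*L})$.*

The second assertion follows from the first. Indeed, for large $x$ the inequality $L\le x^3$ implies $L'\le(\log_2x)^3$, so $\log^*L+O(1)$ iterations reach a bounded value.

For the rest of this section put $c=C(L')$ and $\varepsilon=2^{-L-2}$. Note that $e^{-R/2}\le\varepsilon$ and $2^{L+1-R}\le\varepsilon$. All groups considered have $J\le L$ and $\operatorname{len}G\le2^L$.

### 4.1 The induction scheme

Fix a scale system and a nondecreasing superadditive function $F$ with $F(0)=0$. For two choices of $F$ we prove, by induction on $|G|$, that
$$S\text{ is }F\text{-rich in }G\ \Longrightarrow\ \beta_G(S)\le\varepsilon\operatorname{len}G.\tag{9}$$
We may assume that $G\neq0$ and that no term is zero.

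Suppose some subgroup $0<K<G$ has $|S\cap K|\ge F(\lambda(K))$, and take a minimal one. For $K'<K$, the number of terms in $K$ but not in $K'$ is at least
$$F(\lambda(K))-F(\lambda(K'))\ge F(\lambda(K)-\lambda(K')).$$
So $S\cap K$ is $F$-rich in $K$. Also $S$ is $F$-rich in $G/K$. Then (9) follows from (4) and induction.

Otherwise, since $|S|\ge F(\lambda(G))$, we have
$$|S\setminus K|\ge F(\lambda(G))-F(\lambda(K))\qquad\text{for all }K\le G.\tag{10}$$
It now suffices to construct random $P$ and $K_1$ that satisfy (5) and have the following property:

$(*)$ With probability at least $1-\varepsilon$, we have $K_1\ne0$ and $S-P$ is $F$-rich in $G/K_1$.

Indeed, induction then gives $\beta_G(S)\le\varepsilon+\varepsilon(\operatorname{len}G-1)$.

### 4.2 Small exponent

**Claim A.** *If $\ell_J\le N$, then every $(c+6)$-rich sequence has $\beta_G(S)\le\varepsilon\operatorname{len}G$.*

*Proof.* Put $B=RN$. We prove (9) for $F(x)=c\|x\|+6(\|x\|-B)_+$.

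If $\Phi(G)\le2B$, then $\operatorname{len}G\le2^{L'}$ and $J\le L'$, so $S$ covers $G$ by the definition of $c$. Assume therefore that $\Phi(G)>2B$ and that (10) holds. The right side of (10) is then at least $(c+3)(\Phi(G)-\Phi(K))$. By Lemma 6, $S$ contains a $c$-rich $S'$ and a disjoint $3$-rich $S''$.

Probe terms of $S''$ outside $K_1$, taking $m$ to be their order modulo $K_1$. Stop when $\Phi(K_1)\ge B$ or after $3B$ probes. A term is always available, since $|S''\setminus K_1|>3B$ while $\Phi(K_1)<B$. By (8), a success increases $\Phi(K_1)$ by at least $\Phi(C_m)\ge m$. So by (6) we end with $\Phi(K_1)\ge B$ with probability at least $1-\varepsilon$.

In that event let $K\supseteq K_1$ and $y=\Phi(G)-\Phi(K)$. Using $S'$ for the first bound and (10) for the second,
$$|(S-P)\setminus K|\ge\max\{cy,\ (c+6)y-3B\}\ge F(d(K)).$$
By (7), this proves $(*)$. ∎

### 4.3 Arbitrary exponent

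Put $e_k=\lfloor\ell_k/R^2\rfloor$ and $U(x)=\sum_k\min\{x_k,2R\}$, so that $U(x)\le R^2$. For integers $u\ge0$ define
$$\varphi_{k,u}(y)=(17c\,\ell_k+ue_k)\,y+6\ell_k(y-R)_+,\qquad F_u(x)=\sum_k\varphi_{k,u}(x_k),$$
and put $F(x)=F_{U(x)}(x)$. Each $F_u$ is superadditive, $F_u$ increases with $u$, and $U$ is nondecreasing. So $F$ is nondecreasing and superadditive. Moreover $17c\|x\|\le F(x)\le24c\|x\|$.

**Claim B.** *Statement (9) holds for this $F$.*

This implies Proposition 8. By Lemma 6, a $48c$-rich sequence contains two disjoint $24c$-rich sequences. Each has $\beta_G\le1/4$, so together they cover $G$.

*Proof of Claim B.* Assume (10). Write $\lambda=\lambda(G)$ and $u=U(\lambda)$. Let $j$ be the largest index with $\lambda_j>0$, and put $n=\ell_j$. Then $nG=0$. If $n\le N$, apply Claim A to the scales $\ell_0,\dots,\ell_j$. So assume $n>N$.

From (10),
$$|S\setminus K|\ \ge\ F_u(\lambda)-F_u(\lambda(K))\ \ge\ F_u(d(K)).\tag{11}$$
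Put $E=\sum_ke_k\lambda_k$. We establish $(*)$ in three cases, which together are exhaustive.

**Case 1: $\lambda_j\ge2R$.**

The $j$th summand of the middle expression in (11) is at least $(17cn+ue_j+3n)\,d_j(K)$. By Lemma 6 there are disjoint subsequences $S',S''$ such that
$$|S'\setminus K|\ge F_u(d(K))\ \text{ whenever } d_j(K)\le R,\qquad |S''\setminus K|\ge3n\,d_j(K)\ \text{ for all }K.$$

Probe terms of $S''$ outside $K^+=\{g:\ell_{j-1}g\in\ell_{j-1}K_1\}$, with $m=n$. Stop when $\lambda_j(K_1)\ge R$ or after $3Rn$ probes. Since $\lambda_j(K^+)=\lambda_j(K_1)$, a term is always available. Each success increases $\lambda_j(K_1)$. So by (6), $\lambda_j(K_1)\ge R$ with probability at least $1-\varepsilon$.

In that event let $K\supseteq K_1$. If $d_j(K)\le R$, then $S'$ supplies $F_u(d(K))$ terms outside $K$. If $d_j(K)>R$, then
$$\varphi_{j,u}(\lambda_j)-\varphi_{j,u}(\lambda_j(K))=\varphi_{j,u}(d_j(K))+6nR,$$
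so (11) has a surplus of at least $6nR\ge|P|$. Either way $|(S-P)\setminus K|\ge F_u(d(K))\ge F(d(K))$. This proves $(*)$.

**Case 2: $\lambda_j<2R$ and $E\ge Rn$.**

If $\lambda_j(K)=0$, then $U(\lambda(K))\le u-1$, and (10) gives
$$|S\setminus K|\ge E+F_{u-1}(\lambda)-F_{u-1}(\lambda(K))\ge Rn+F_{u-1}(d(K)).$$
For all other $K$, (11) gives $|S\setminus K|\ge F_{u-1}(d(K))$. Apply Lemma 6 with the additional rank function $K\mapsto Rn\min\{\lambda_j(K),1\}$. We obtain a subsequence $P$ of $Rn$ terms, each with $\ell_{j-1}g\ne0$, such that $S-P$ is $F_{u-1}$-rich.

Probe every term of $P$ with $m=n$. With probability at least $1-e^{-R}$ there is a success. Then every $K\supseteq K_1$ has $d_j(K)<\lambda_j<2R$. Hence $U(d(K))\le u-1$ and $F(d(K))\le F_{u-1}(d(K))$. This proves $(*)$.

**Case 3: $E<Rn$.**

Here the part of $G$ at the largest scales is small, and we cover some of it using the definition of $c$.

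*Choice of scale.* Put $M(t)=\sum_{\ell_k>t}\ell_k\lambda_k$ and $t_i=n/R^i$. If $\ell_k\ge R^2$, then $e_k\ge\ell_k/(2R^2)$. Since $t_{i_0+1}>R^2$, we get
$$n\le M(t_1)\le M(t_{i_0+1})\le2R^3n .$$
So some $i\in\{1,\dots,i_0\}$ has $M(t_{i+1})\le2M(t_i)$. Let $\ell=\ell_h$ be the largest scale that is at most $t_{i+1}$.

Give $H=\ell G$ the scale system $(\ell_k/\ell)_{h\le k\le j}$, and write $\Phi'$ for its function $\Phi$. Then $\Phi'(H)=M(t_{i+1})/\ell$. Moreover
$$j-h\le1+\log_2N\le L',\qquad \operatorname{len}H=\lambda_{h+1}\le M(t_{i+1})/t_{i+1}\le2RN.$$
Thus in every subgroup of $H$, sequences that are $c$-rich for $\Phi'$ cover.

By (11) and Lemma 6, there are disjoint subsequences $S_k$ with
$$|S_k|=\varphi_{k,u}(\lambda_k),\qquad |S_k\setminus K|\ge\varphi_{k,u}(d_k(K))\quad\text{for all }K.\tag{12}$$
Taking $K$ to be the kernel of multiplication by $\ell_{k-1}$ shows that $\ell_{k-1}g\ne0$ for every $g\in S_k$. Let $P_0$ be the union of the $S_k$ with $\ell_k>t_i$. Then
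$$|P_0|\ge17c\,M(t_i)>8c\,\ell\,\Phi'(H).$$

*Choice of $P$.* For $T\subseteq P_0$ and $K\le H$, let $T[K]$ count the terms $g$ of $T$ with $\ell g\in K$. Put
$$\nu(T)=\max_{K\le H}\big(T[K]-2c\,\Phi'(K)\big),\qquad\theta=\frac1{2\ell}.$$
Choose $P\subseteq P_0$ maximizing $\mathbb E\,\nu(P_\theta)-\theta|P|/2$, where $P_\theta$ is a sample of $P$ at rate $\theta$. The value at $P_0$ is at least $\theta|P_0|/2-2c\Phi'(H)>0$, so $P$ is nonempty.

Fix $g\in P$. Adding one term changes $\nu$ by $0$ or $1$. Comparing $P$ with $P-g$ therefore shows that $\nu(T\cup g)>\nu(T-g)$ with probability at least $1/2$, for $T=P_\theta$. In that event, a maximizing subgroup $K$ for $T\cup g$ satisfies
$$\ell g\in K,\qquad (T\cup g)[K]-(T\cup g)[K']\ge2c\big(\Phi'(K)-\Phi'(K')\big)\ \text{ for all }K'\le K.\tag{13}$$
Let $\mathcal A_g$ be the family of $T\subseteq P$ for which some $K\le H$ satisfies (13). It is upward closed, and $\Pr_\theta(\mathcal A_g)\ge1/2$.

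*Choice of $K_1$.* Boost every term of $P$ by $\ell$. The surviving terms form a sample $T$ of $P$ at rate $2\theta$. Let $K_1\le H$ maximize $\psi(K)=T[K]-c\,\Phi'(K)$. The elements $\ell g$ with $g\in T$ that lie in $K_1$ form a $c$-rich sequence in $K_1$, so they cover $K_1$. Hence (5) holds.

Fix at most $2^L$ terms of $P$ that generate $\langle P\rangle$. By Lemma 7 and Markov's inequality, with probability at least $1-2^{L+1-R}\ge1-\varepsilon$, the set $T$ needs fewer than $R$ additions to enter $\mathcal A_g$ for each of these generators $g$. Assume this event. Then each generator $g$ has a subgroup $K_g\ni\ell g$ with
$$T[K_g]-T[K']\ge2c\big(\Phi'(K_g)-\Phi'(K')\big)-R\qquad\text{for all }K'\le K_g.$$

Take $K'=K_g\cap K_1$. The function $\psi$ is supermodular and $K_1$ maximizes it, so $\psi(K_g)\le\psi(K')$. Together with the last inequality this gives $\Phi'(K_g)-\Phi'(K')\le R$.

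If $k\le j$ and $\ell_k>t_i$, the coefficient $\ell_k/\ell$ in $\Phi'$ exceeds $R$. Therefore $(\ell_{k-1}/\ell)K_g=(\ell_{k-1}/\ell)K'\subseteq K_1$. As this holds for all the generators,
$$\ell_{k-1}g\in K_1\qquad\text{for all }k\text{ and all }g\in P\cap S_k.\tag{14}$$
Since $P$ is nonempty, it follows that $K_1\ne0$.

*Richness of the remainder.* Let $K\supseteq K_1$, and put $K^{(k)}=\{g:\ell_{k-1}g\in\ell_{k-1}K+K_1\}$. This subgroup contains $K$, and by (14) it contains $P\cap S_k$. Also
$$\ell_{k-1}K^{(k)}=\ell_{k-1}G\cap(\ell_{k-1}K+K_1),$$
so $d_k(K^{(k)})$ equals the number $\bar d_k$ in (7). By (12),
$$|(S-P)\setminus K|\ge\sum_k|S_k\setminus K^{(k)}|\ge F_u(\bar d)\ge F(\bar d).$$
This proves $(*)$, and with it Claim B and Proposition 8. ∎

## 5. Proof of Theorem 2

It remains to remove the dependence on the number of scales. By Proposition 5, we may assume that $r$ exceeds a large absolute constant. Put $c=C(r)=O(48^{\log^*r})$.

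**Claim C.** *Let $G\ne0$ have rank at most $r$, and let $S$ consist of at least $(32c+3)\,\mathsf d^*(G)$ nonzero terms. Then $S\cap H$ covers $H$ for some subgroup $H\ne0$.*

Theorem 2 with the constant $32c+3$ follows by induction on $|G|$. Its hypothesis passes to $G/H$, and (4) then shows that $S$ covers $G$.

*Proof of Claim C.* Choose a scale system whose successive ratios are prime, which contains every invariant factor of $G$, and which ends at $n=\exp(G)$. Then $\lambda_k(G)\le r(J-k+1)$, and
$$\Phi(G)\le\sum_an_a\sum_{i\ge0}(i+1)2^{-i}\le8\,\mathsf d^*(G).$$

If $n<r^6$, then $J\le r$ and $\operatorname{len}G\le2^r$. A subgroup $H$ maximizing $|S\cap H|-c\,\Phi(H)$ is nonzero, and $S\cap H$ is $c$-rich in it. So we are done in this case.

Now let $n\ge r^6$, and let $\ell=\ell_h$ be the largest scale that is at most $n/r^6$. Then $J-h\le1+6\log_2r$ and $\operatorname{len}(\ell G)\le\Lambda:=r(J-h)$. Put
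$$c_k=2c\,\ell_k+r^4\min\{\ell_k,\ell\},\qquad\Psi=\sum_kc_k\lambda_k .$$
The second summands of the $c_k$ contribute $O(r^5\ell\log^2r)\le n-1$ to $\Psi(G)$. Hence $\Psi(G)\le(16c+1)\mathsf d^*(G)$.

Choose $H$ maximizing $|S\cap H|-2\Psi(H)$. It is nonzero. From now on we compute $d_k$ inside $H$. By Lemma 6, $S\cap H$ contains two disjoint families $(S_k)_k$ of disjoint subsequences, each satisfying
$$|S_k|=c_k\lambda_k(H),\qquad|S_k\setminus K|\ge c_k\,d_k(K)\quad\text{for all }K\le H.$$
It suffices to show that the union of one family has $\beta_H<1/2$.

*The low scales cover $H/\ell H$.* If $K\supseteq\ell H$, then $\lambda_k(H/K)=0$ for $k>h$. By (7) and (8), the sequences $S_1,\dots,S_h$ have at least $r^4\,\mathsf d^*(H/K)$ terms outside $K$. So they cover $H/\ell H$ by Proposition 5.

*The boosted high scales cover $\ell H$.* For each $k>h$, boost all terms of $S_k$ by $\ell$, and let $T_k$ be the surviving terms. Put $x=c_k/\ell\ge r^4$. We bound the probability that the following fails:
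$$|T_k\setminus K|\ge\tfrac x2\,d_k(K)\qquad\text{for all }K\le H.\tag{15}$$

If (15) fails for $K$, choose $Y\subseteq T_k\cap K$ with $|Y|\le\Lambda$ and $\ell_{k-1}\langle Y\rangle=\ell_{k-1}\langle T_k\cap K\rangle$. Put $K_Y=\{g\in H:\ell_{k-1}g\in\ell_{k-1}\langle Y\rangle\}$. This subgroup contains $T_k\cap K$ and has $d_k(K_Y)\ge d_k(K)\ge1$. So (15) also fails for $K_Y$.

For fixed $Y$, the event $Y\subseteq T_k$ is independent of $|T_k\setminus K_Y|$. By the Chernoff bound and $|S_k|/\ell\le x\Lambda$, the failure probability is at most
$$\sum_{|Y|\le\Lambda}\ell^{-|Y|}e^{-x/8}\le(1+x\Lambda)^{\Lambda}e^{-x/8}\le e^{-r}.$$

Thus (15) holds for all $k>h$ with probability at least $1-re^{-r}$. Since $x/2\ge c\,\ell_k/\ell$, the elements $\ell g$ with $g\in\bigcup T_k$ then form a $c$-rich sequence in $\ell H$ for the scales $\ell_k/\ell$. They cover $\ell H$, because $J-h\le r$ and $\Lambda\le2^r$.

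In that event the boosted family covers $H$. So the original family has $\beta_H\le re^{-r}<1/2$. ∎

This completes the proofs of Theorems 1 and 2.

## 6. The additive basis conjecture

As in [1, 17], we show that a product of linear forms is nonzero in the squarefree algebra. The support condition below is the one used by Yu [17]. We replace his induction for $p=3$ by a vanishing theorem for the complex arising from Tate's resolution [15]. Its proof is in the spirit of Dade's lemma [2].

Let $\Bbbk$ be the algebraic closure of $\mathbb F_p$. For a finite set $X$, put $A_X=\Bbbk[x_k:k\in X]/(x_k^2:k\in X)$. Let $u_1,\dots,u_r$ be linear forms in $A=A_X$, not necessarily independent. Each satisfies $u_i^p=0$.

For a subspace $W\le\Bbbk^r$, let $\operatorname{supp}W$ be the set of variables that occur in some $\sum a_iu_i$ with $a\in W$. Put
$$\mu=\min_{W\le\Bbbk^r}\Big((p-1)(r-\dim W)+\tfrac12|\operatorname{supp}W|\Big).$$
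Taking $W=0$ shows that $\mu\le(p-1)r$.

Let $\xi_1,\dots,\xi_r$ be exterior variables with contractions $\partial_1,\dots,\partial_r$. Define
$$\mathcal C=A\otimes\textstyle\bigwedge(\xi_1,\dots,\xi_r)\otimes\Bbbk[z_1,\dots,z_r],\qquad D=\sum_i\big(u_i\xi_i+z_iu_i^{p-1}\partial_i\big).$$
Then $D^2=\sum z_iu_i^p=0$. For homogeneous $m\in A$, give the element $m\,\xi_Iz^\alpha$
$$\text{cohomological degree }\ |I|+2|\alpha|,\qquad\text{weight }\ \deg m+\big(\tfrac p2-1\big)|I|.$$
The map $D$ raises cohomological degree by $1$ and weight by $p/2$. Multiplication by $z_i$ commutes with $D$ and preserves weight.

**Proposition 9.** *The cohomology $H(\mathcal C)$ vanishes in all weights less than $\mu$.*

*Proof.* We induct on $r$. For $r=0$ we have $\mu=0$, and all weights are nonnegative. Let $r\ge1$, and let $\mathcal N$ be the part of $H(\mathcal C)$ of weight less than $\mu$. It is a finitely generated graded $\Bbbk[z]$-module.

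**Step 1: one linear form.** Put $y=u_1$, and let $T$ be its set of variables. A *string* of length $s$ is a graded $\Bbbk[y]$-module with basis $v,yv,\dots,y^{s-1}v$ and with $y^sv=0$. We claim that $A_T$ is a direct sum of a free $\Bbbk[y]/(y^p)$-module and strings of length less than $p$ whose degrees are centred at $|T|/2$. (Compare [10].)

Add one variable $x$ at a time, rescaled so that $y$ becomes $y+x$. A free module becomes an extension of two free modules, so it stays free. For a string of length $s<p$ generated by $v$, put $v'=yv-(s-1)xv$. Then
$$(y+x)^{k+1}v=y^{k+1}v+(k+1)xy^kv,\qquad(y+x)^kv'=y^{k+1}v+(k+1-s)xy^kv.$$
Since $s\ne0$ in $\Bbbk$, the vectors $v$ and $v'$ generate complementary strings of lengths $s+1$ and $s-1$. Both centres are higher by $1/2$, and a string of length $p$ is free. This proves the claim.

Now consider the complex
$$A_T\xrightarrow{\,y\,}A_T\,\xi_1\xrightarrow{\,y^{p-1}}A_T\,z_1\xrightarrow{\,y\,}A_T\,\xi_1z_1\longrightarrow\cdots,$$
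and call its cohomology groups $H^t$. Free summands contribute nothing for $t\ge1$. A string of length $s<p$ contributes its top vector when $t$ is even, and its bottom vector when $t$ is odd. The top vector has degree at least $|T|/2$. The bottom vector has degree $|T|/2-(s-1)/2$, and the factor $\xi_1$ adds weight $(p-2)/2$. So for $t\ge1$, all weights in $H^t$ are at least $|T|/2$.

**Step 2: $\mathcal N$ is finitely generated over $\Bbbk[z_2,\dots,z_r]$.** Write $D=D_1+D'$, where $D_1$ is the summand with $i=1$. This makes $\mathcal C$ a first-quadrant double complex. Put
$$\mathcal E=\textstyle\bigwedge(\xi_2,\dots,\xi_r)\otimes\Bbbk[z_2,\dots,z_r],\qquad\mathcal C^0=\ker(y:A\to A)\otimes\mathcal E.$$
Then $\mathcal C^0$ is a subcomplex, and the $D_1$-cohomology of $\mathcal C/\mathcal C^0$ is
$$\bigoplus_{t\ge1}H^t\otimes A_{X\setminus T}\otimes\mathcal E.$$

Filter each $H^t$ by degree. On the successive quotients, the variables in $T$ act as zero. So these quotients, with the differential $D'$, are sums of copies of our complex for the restrictions of $u_2,\dots,u_r$ to $X\setminus T$. By Step 1, their weights are shifted up by at least $|T|/2$.

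Let $\mu'$ be the number $\mu$ for the restricted forms. Taking $W=\Bbbk\oplus W'$ in the definition of $\mu$ shows that $|T|/2+\mu'\ge\mu$. By induction and the spectral sequence of the double complex, $H(\mathcal C/\mathcal C^0)$ vanishes in weights less than $\mu$.

Hence $H(\mathcal C^0)\to H(\mathcal C)$ is onto in these weights. Since $H(\mathcal C^0)$ is finitely generated over $\Bbbk[z_2,\dots,z_r]$, so is $\mathcal N$.

**Step 3: $\mathcal N$ is finite-dimensional.** Let $a\in\Bbbk^r$ with $a_1=1$, and replace $u_1$ by $\sum a_iu_i$. This does not change $\mu$. Build the complex for the new forms on the same space $\mathcal C$, using the variables
$$\xi_1,\qquad z_1,\qquad \xi_i-a_i\xi_1,\qquad z_i-a_i^pz_1\qquad(i\ge2).$$
The old and new differentials both have the form $\sum u_i\xi_i+\sum h_i\partial_i$. In each, the $h_i$ are polynomials of degree $p-1$ in the $u$'s and degree $1$ in the $z$'s. In each, $\sum h_iu_i=\sum z_iu_i^p$ as formal polynomials, because the Frobenius map is additive.

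By exactness of the Koszul complex of the formal variables $u_i$, the two differentials differ by
$$\sum_{i<j}b_{ij}\,(u_j\partial_i-u_i\partial_j),$$
where $b_{ij}$ has degree $p-2$ in the $u$'s and degree $1$ in the $z$'s. The operator $1+b_{ij}\partial_i\partial_j$ has inverse $1-b_{ij}\partial_i\partial_j$, is $\Bbbk[z]$-linear, and preserves both gradings. Conjugating by it adds exactly $b_{ij}(u_j\partial_i-u_i\partial_j)$ to any differential of the above form. So the two complexes are isomorphic over $\Bbbk[z]$.

By Step 2, $\mathcal N$ is therefore finitely generated over $\Bbbk[z_i-a_i^pz_1:i\ge2]$. The same holds after permuting the indices, and every element of $\Bbbk$ is a $p$th power. So $\mathcal N/\mathfrak p\mathcal N$ is finite-dimensional whenever $\mathfrak p$ is the ideal of a line through the origin of $\Bbbk^r$.

The support of $\mathcal N$ is thus a closed cone containing no such line. It is contained in $\{0\}$, and $\mathcal N$ is finite-dimensional.

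**Step 4: $\mathcal N=0$.** Suppose not, and put $\mathcal C_s=\mathcal C/(z_1,\dots,z_s)\mathcal C$. We show by induction on $s$ that the part of $H(\mathcal C_s)$ of weight less than $\mu-sp/2$ is finite-dimensional and contains a nonzero class of cohomological degree at least $s$. The case $s=0$ holds by Step 3.

Multiplication by $z=z_{s+1}$ is injective on $\mathcal C_s$. So for each weight $w$ there is an exact sequence
$$H(\mathcal C_s)_w\longrightarrow H(\mathcal C_{s+1})_w\longrightarrow\ker\big(z\mid H(\mathcal C_s)_{w+p/2}\big)\longrightarrow0,$$
whose second map lowers cohomological degree by $1$. This gives finite-dimensionality for $s+1$.

On the finite-dimensional graded part of $H(\mathcal C_s)$, the map $z$ is nilpotent. Multiplying the given class by a suitable power of $z$ produces a nonzero class in $\ker z$, still of degree at least $s$. A preimage of it in $H(\mathcal C_{s+1})$ is the required class for $s+1$.

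For $s=r$ we obtain a nonzero class of $\mathcal C_r=A\otimes\bigwedge(\xi)$ of degree at least $r$ and of weight less than $\mu-rp/2\le(p/2-1)r$. But every element of degree at least $r$ is a multiple of $\xi_1\cdots\xi_r$, so its weight is at least $(p/2-1)r$. This contradiction proves the proposition. ∎

**Proof of Theorem 3.** Write $S=(g_k)_{k\in X}$, and put $u_i=\sum_kg_{k,i}\,x_k$, where $g_{k,i}$ is the $i$th coordinate of $g_k$.

Let $W\le\Bbbk^r$. The terms $g_k$ whose variables are not in $\operatorname{supp}W$ span a subspace $K\le\mathbb F_p^r$ that is orthogonal to $W$. Hence $\operatorname{codim}K\ge\dim W$, and
$$|\operatorname{supp}W|\ge|S\setminus K|\ge2(p-1)\dim W.$$
So $\mu=(p-1)r$.

Choose a monomial in $u_1,\dots,u_r$ of maximal degree among those that are nonzero in $A$. It is killed by every $u_i$, so it is a nonzero element of $H^0(\mathcal C)$, of weight equal to its degree. By Proposition 9, this degree is at least $(p-1)r$. Since $u_i^p=0$, we conclude that
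$$u_1^{p-1}\cdots u_r^{p-1}\ne0\quad\text{in }A.$$

Given $v\in\mathbb F_p^r$, consider the polynomial $\prod_i\big(1-(u_i(x)-v_i)^{p-1}\big)$. It contains a squarefree monomial of top degree $(p-1)r$. That monomial survives reduction modulo all $x_k^2-x_k$, so the polynomial is nonzero at some $x\in\{0,1\}^X$. At this point $\sum_kx_kg_k=v$.

Finally, every basis has at least $\operatorname{codim}K$ vectors outside a subspace $K$. So a union of $2(p-1)$ bases satisfies the hypothesis. ∎

It remains open whether Theorem 2 holds for all finite abelian groups with an absolute constant. That would give $\mathsf D(G)=O(\mathsf D^*(G))$.
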